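# Global Uniqueness for the Inverse Spectral Problem in a Rectangle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be a smooth real function on the closed rectangle $[0,a]\times[0,b]$. We give explicit conditions under which the Dirichlet spectrum of $-\Delta+q$, or its Neumann spectrum, determines $q$ among all smooth potentials, up to the reflections of the rectangle. The conditions hold on an open dense set of smooth potentials, and for every real-analytic potential outside five hyperplanes. The result is proved for almost every ratio $a/b$ and, using a theorem of W. Kim on quadratic forms, whenever $a^2/b^2$ is Diophantine. The proof exploits the singularities that even reflection of $q$ creates at the corners.

## § 1. Introduction

Let $R=[0,a]\times[0,b]$, let $q\in C^\infty(R)$ be real and smooth up to the boundary, and let $H=-\Delta+q$. We fix either the Dirichlet or the Neumann condition on all of $\partial R$. Two potentials are isospectral if they give the same eigenvalues with the same multiplicities. The four reflections
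$$q(x_1,x_2),\quad q(a-x_1,x_2),\quad q(x_1,b-x_2),\quad q(a-x_1,b-x_2)$$
are always isospectral. We call $q$ *spectrally determined* if no other potential in $C^\infty(R)$ is isospectral to it.

On an interval, every smooth potential belongs to an infinite-dimensional family with a common Dirichlet spectrum [PT]. The same is therefore true of $q_1(x_1)+q_2(x_2)$ on $R$. We will show that in two dimensions this behavior is confined to a nowhere dense set.

Extend $q$ to a function $Q$ on $\mathbb R^2$ that is even in each variable and has periods $2a$ and $2b$. Then
$$Q(x)=\sum_{g\in\Gamma}\hat Q(g)e^{ig\cdot x},\qquad \Gamma=\frac\pi a\mathbb Z\times\frac\pi b\mathbb Z .$$
A vector $g$ is *oblique* if $g_1g_2\ne0$. Each primitive $\delta\in\Gamma$ has a directional potential, which we normalize as
$$p_\delta(s)=|\delta|^{-2}\sum_{j\neq0}\hat Q(j\delta)e^{ijs}.\tag{1}$$

Eskin and Ralston [ER] studied potentials for which $Q$ is real-analytic, with $a^2/b^2$ irrational. They showed that the spectrum of $H$ fixes the spectra of the directional potentials, and deduced that this class contains no continuous isospectral deformations. Their invariants leave a sign undetermined for each open gap of each $p_\delta$, so in general a Cantor set of candidates remains. They raised the problem of reducing this set to the trivial symmetries.

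We prove such a uniqueness theorem in $C^\infty(R)$ under two hypotheses. Put $w=\partial_1\partial_2q$.

**(A)** For all four choices of signs $s_1,s_2=\pm1$,
$$w(0,0)+s_1w(a,0)+s_2w(0,b)+s_1s_2w(a,b)\ne0 .$$

**(B)** Neither of the functions
$$M_1(x_1)=\int_0^b(b-2x_2)\,q\,dx_2,\qquad M_2(x_2)=\int_0^a(a-2x_1)\,q\,dx_1$$
is constant on any interval.

We also need an arithmetic condition on $R$, called admissibility and defined in § 4. We prove there that $R$ is admissible for almost every value of $a/b$. A theorem in the preprint [K] shows that it is admissible whenever $a^2/b^2$ is Diophantine, that is, irrational and not a Liouville number. Nothing else in the paper depends on [K].

**Theorem 1.1.** *Let $R$ be admissible. Every $q\in C^\infty(R)$ that satisfies* (A) *and* (B) *is spectrally determined.*

There is no assumption of smallness, symmetry or analyticity, and the competing potential is only assumed smooth. For example, the theorem applies to $e^{x_1+x_2}$, to $x_1^2x_2^2$, and to every smooth potential that is $C^2$-close to one of these.

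**Theorem 1.2.** *Let $R$ be admissible.*

*a) The spectrally determined potentials contain a dense subset of $C^\infty(R)$ that is open in the $C^2$ topology.*

*b) A potential that is real-analytic on $R$ is spectrally determined if the four numbers in* (A) *and the number $\int_R(a-2x_1)(b-2x_2)\,q\,dx$ are nonzero.*

Potentials symmetric about both midlines of $R$ do not satisfy (A). For them we obtain a two-dimensional counterpart of Borg's theorem [Bo] on symmetric potentials.

**Theorem 1.3.** *Let $R$ be admissible, and let $q,\tilde q\in C^\infty(R)$ be isospectral and symmetric about both midlines. Suppose that $w(0,0)\neq0$ and that the restriction of $q$ to $[0,a/2]\times[0,b/2]$ satisfies* (B) *for that rectangle. Then $\tilde q=q$.*

Condition (A) makes $Q$ singular at a corner, and the proof depends on this singularity. It opens all the high gaps of the oblique directional potentials and makes their signs depend only on parity (§ 2). It also prevents a change of sign in finitely many gaps (§ 3). In § 4 and § 5 we find isolated eigenvalues of $H$ and read two families of invariants from their asymptotics. The first family determines the oblique Fourier coefficients of $Q$ up to three signs (§ 6). The second removes the one sign that reflections do not account for, and determines the coefficients on the axes (§ 7).

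Potentials with smooth extension $Q$, including those of [ER], do not satisfy (A), and we prove nothing about them. We also do not treat rational $a^2/b^2$ or higher dimensions.

The closest earlier work, besides [ER], concerns tori. Eskin, Ralston and Trubowitz [ERT1], [ERT2] introduced directional potentials and found a dense set of analytic potentials that are determined within the analytic class. Waters [W] enlarged their class of rigid potentials. For smooth periodic potentials, Veliev [V] obtained invariants from the full Floquet spectrum. The quadratic part of our second invariant is the one in [ERT2], and the use of approximate eigenfunctions goes back to [ERT1]. Symmetric potentials on a rectangle were studied perturbatively in [Ba] and [KM]. Isolated high eigenvalues are used in [F], [FKT] and, for almost every rectangle, in [HM]. We know of no earlier result that gives an open set of smooth potentials, each determined by one spectrum of $-\Delta+q$.

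## § 2. Corners and Gaps

Duhamel's formula gives $\operatorname{Tr}(e^{-tH}-e^{t\Delta})\to-(4\pi)^{-1}\int_Rq$ as $t\to0$. Isospectral potentials therefore have the same mean, and from now on all potentials have mean zero. A tilde marks objects built from $\tilde q$.

We write $\langle t\rangle=1+|t|$ and $\underline g=\min(|g_1|,|g_2|)$. The class of $g$ in $\Gamma/2\Gamma=(\mathbb Z/2)^2$ is denoted by $[g]$. Integration by parts in
$$\hat Q(g)=\frac1{ab}\int_Rq(x)\cos g_1x_1\cos g_2x_2\,dx$$
gives
$$|\hat Q(g)|\le C\varpi(g),\qquad \varpi(g)=\langle g_1\rangle^{-2}\langle g_2\rangle^{-2},\tag{2}$$
and, for oblique $g$ and every $N$,
$$\hat Q(g)=g_1^{-2}g_2^{-2}\Big(\sum_{0\le i,j<N}c^{ij}_{[g]}\,g_1^{-2i}g_2^{-2j}+O(\underline g^{-2N})\Big).\tag{3}$$
Put $c_\alpha=c_\alpha^{00}$. The four numbers $ab\,c_\alpha$ are those in (A). Integration by parts in $x_1$ alone shows that
$$\beta_1(g)=\lim_{t\to\infty,\ t\in g_1+(2\pi/a)\mathbb Z}t^2\,\hat Q(t,g_2)\tag{4}$$
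exists, and by (2) it is $O(\langle g_2\rangle^{-2})$. We define $\beta_2(g)$ symmetrically.

An *oblique cone* is a closed cone that meets the axes only at $0$. We call a function $S$ on the oblique vectors of $\Gamma$ *expandable* if $S(g)\sim\sum_{n\ge0}S_{[g],n}(g)$ at infinity in every oblique cone. Here $S_{\alpha,n}$ is a rational function, homogeneous of degree $-n$, with poles only on the axes. By (3), $\hat Q$ is expandable.

**Lemma 2.1.** *Let $S$ be expandable. Suppose that $S(\delta)$ and $S(2\delta)$ are $O(|\delta|^{-N})$ for primitive $\delta$ in every oblique cone. Then $S(g)=O(|g|^{-N})$ in every oblique cone.*

Proof. Otherwise, for some $\alpha$, the first nonzero term $S_{\alpha,n}$ has $n<N$. This term has no zeros in some oblique cone with nonempty interior. Such a cone contains arbitrarily long primitive vectors of each nonzero class. Evaluating at $\delta$ if $\alpha\ne0$, and at $2\delta$ if $\alpha=0$, gives a contradiction. ∎

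Let $\mathcal P$ be the space of real, even, $2\pi$-periodic functions of mean zero that are smooth on $[0,\pi]$. Derivatives at $0$ and $\pi$ are taken from inside $[0,\pi]$. For $p\in\mathcal P$,
$$\hat p(j)\sim\frac1\pi\sum_{n\ge1}(-1)^n\big[p^{(2n-1)}(0)-(-1)^jp^{(2n-1)}(\pi)\big]j^{-2n}.\tag{5}$$
Conversely, an even function whose coefficients have an expansion of this form is smooth on $[0,\pi]$, as one sees by subtracting even extensions of polynomials. Thus $p_\delta\in\mathcal P$ for oblique primitive $\delta$. With $K_\delta=|\delta|^{-2}\delta_1^{-2}\delta_2^{-2}$, comparison of (3) and (5) gives
$$p_\delta'(0)=p_\delta'(\pi)=0,\qquad p_\delta'''(0)=\frac\pi2K_\delta(c_{[\delta]}+c_0),\qquad p_\delta'''(\pi)=\frac\pi2K_\delta(c_{[\delta]}-c_0).\tag{6}$$
Under (A), at least one of these third derivatives is nonzero.

We recall some facts about $L_p=-d^2/ds^2+p$ for $p\in\mathcal P$; see [MW] and [GT]. Let $L_p(\theta)$ be this operator with the condition $\phi(s+2\pi)=e^{2\pi i\theta}\phi(s)$. Its eigenvalues are the roots of $D_p(\lambda)=2\cos2\pi\theta$, where the discriminant $D_p$ is entire.

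The periodic and antiperiodic eigenvalues consist of a simple lowest eigenvalue $\lambda_0$ and pairs $\{\mu_j,\nu_j\}$, $j\ge1$, lying within $\|p\|_\infty$ of $j^2/4$. We label them so that $\mu_j$ has an odd eigenfunction and $\nu_j$ an even one. They are periodic for even $j$ and antiperiodic for odd $j$. The signed gap is $\gamma_j(p)=\nu_j-\mu_j$. The discriminant determines $|\gamma_j|$, and translation of $p$ by $\pi$ multiplies $\gamma_j$ by $(-1)^j$.

**Lemma 2.2.** *For oblique primitive $\delta$,*
$$\gamma_j(p_\delta)=2K_\delta\,j^{-4}\big(c_{[j\delta]}+o(1)\big)\qquad\text{as } j\underline\delta\to\infty .\tag{7}$$

Proof. We use the Lyapunov–Schmidt reduction, as in [KaM]. Put $p=p_\delta$. Then $|\hat p(n)|\le K\langle n\rangle^{-4}$ with $K=CK_\delta$, and $K/j\to0$. In particular $\mu_j$ and $\nu_j$ lie in the interval $|\lambda-j^2/4|\le j/4$.

Let $f_n=e^{i(n-j/2)s}$. For $\lambda$ in that interval, let $P$ annihilate $f_0$ and $f_j$ and multiply every other $f_n$ by $(\lambda-(n-j/2)^2)^{-1}$. These multipliers are at most $4/j$ in modulus. Put $T(\lambda)=\sum_{l\ge0}p(Pp)^l$. Eliminating the components other than $f_0,f_j$ from the eigenvalue equation gives
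$$\lambda-j^2/4=\langle Tf_j,f_j\rangle\pm\langle Tf_0,f_j\rangle,$$
with the plus sign for $\nu_j$ and the minus sign for $\mu_j$.

The first term on the right has $\lambda$-derivative $O(K^2/j^2)$. Multiplication by $p$ has norm $O(K)$ for the norm $\sup_n\langle n\rangle^4|\langle f,f_n\rangle|$. Hence the second term is $\hat p(j)+O(K^2j^{-5})$. Subtracting the two equations gives $\gamma_j=2\hat p(j)+O(K^2j^{-5})$, and (7) follows from (3). ∎

## § 3. A Uniqueness Lemma for Hill's Equation

A smooth even potential remains smooth when the signs of finitely many gaps are changed. The next lemma shows that, for a potential with a singularity, such a change always alters the singularity. It also gives the linearized form of this statement. Part a) is essentially due to Borg [Bo], and the reduction to a rational function follows Hochstadt [Ho].

**Lemma 3.1.** *Let $p,\tilde p\in\mathcal P$, and let $W$ be real, even, $2\pi$-periodic and locally integrable. Call $j\ge1$ matched if $\mu_j=\tilde\mu_j$, $\nu_j=\tilde\nu_j$, and*
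$$\int_0^\pi W\phi\tilde\phi\,ds=0$$
*both for the odd eigenfunctions belonging to $\mu_j$ and for the even eigenfunctions belonging to $\nu_j$. Then $W=0$ in each of the following cases.*

*a) Every $j$ is matched.*

*b) All but finitely many $j$ are matched, $W\in C^\infty(\mathbb R)$, and at one of the points $0,\pi$ we have $p'=\tilde p'=0$ and $p'''=\tilde p'''\neq0$.*

Proof. After a translation by $\pi$, we may assume that the point in b) is $0$. Let $y(s,\lambda)$ solve $L_py=\lambda y$ with $y(\pi)=0$ and $y'(\pi)=1$, and put
$$J(\lambda)=\int_0^\pi Wy\tilde y\,ds .$$
It suffices to prove $J\equiv0$. Indeed, with $t=\pi-s$, the transformation operators [Ma] give
$$2\lambda\,y\tilde y=1-\cos2\sqrt\lambda\,t+\int_0^tN(t,r)(1-\cos2\sqrt\lambda\,r)\,dr$$
with a bounded kernel $N$. So $J\equiv0$ implies a homogeneous Volterra equation for $W$, and then $W=0$.

The zeros of $y(0,\lambda)$ are the $\mu_j$ with $j$ even, and those of $y'(0,\lambda)$ are the $\nu_j$ with $j$ odd. They are simple and distinct, and $J$ vanishes at those with matched index. The usual estimates for $y$ give
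$$\frac{J(\lambda)}{y(0,\lambda)y'(0,\lambda)}=O(|\lambda|^{-1/2})\qquad\text{on the circles }|\lambda|=(n/2+1/4)^2 .$$
In case a) this quotient is entire, so it is zero.

In case b) the quotient is rational. So is $y(0,\lambda)/\tilde y(0,\lambda)$, by Hadamard factorization. Put $\lambda=-z^2$ with $z\to+\infty$, and let $\psi=y/y(0,\lambda)$ and $\zeta=y'/y$. We obtain
$$\int_0^\pi W\psi\tilde\psi\,ds=F(z^2)\,\zeta(0,z)\tag{8}$$
with $F$ rational, and we must show that $F=0$.

The standard WKB estimates give $\psi=O(e^{-zs})$ on $[0,\pi]$ and $\zeta\sim-z+\sum_{n\ge1}\zeta_n(s)z^{-n}$ uniformly on $[0,1]$. From $\zeta'+\zeta^2=p+z^2$ we find
$$\zeta_1=-\frac p2,\qquad\zeta_2=-\frac{p'}4,\qquad\zeta_3=\frac{p^2-p''}8,\qquad\zeta_4=\frac{pp'}4-\frac{p'''}{16}.$$
Since $p'(0)=0$, Taylor expansion gives
$$\frac1z\,\zeta\Big(\frac tz,z\Big)\sim-1+P_2(t)z^{-2}+P_4(t)z^{-4}-p'''(0)P_5(t)z^{-5}+\cdots,\tag{9}$$
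where the $P_i$ are polynomials and
$$P_5(t)=\frac1{16}+\frac t8+\frac{t^2}8+\frac{t^3}{12}.$$

Say that a function of $z$ has *type* $d$ if it has the form
$$Cz^n\big(1+d_2z^{-2}+d_4z^{-4}+dz^{-5}+O(z^{-6})\big),\qquad C\ne0 .$$
Multiplication by a nonzero rational function of $z^2$ preserves the type. So if $F\ne0$, the right side of (8) has type $p'''(0)/16$.

In that case $W$ cannot vanish to infinite order at $0$. Its Taylor series is even, and begins with a multiple of $s^{2n}$, say. Substitute $s=t/z$ on the left of (8), write $\psi\tilde\psi=\exp\int_0^s(\zeta+\tilde\zeta)$, and integrate the expansion given by (9) term by term. The left side has type
$$-2p'''(0)\,\frac{\int_0^\infty t^{2n}e^{-2t}\int_0^tP_5(r)\,dr\,dt}{\int_0^\infty t^{2n}e^{-2t}\,dt}.$$
Since $P_5>0$ on $[0,\infty)$, the two types have opposite signs. This contradiction proves $F=0$. ∎

## § 4. Isolated Eigenvalues

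Let $\mathbb T=\mathbb R^2/(2a\mathbb Z\times2b\mathbb Z)$ and $e_k=e^{ik\cdot x}$. Inner products on $\mathbb T$ and on the circle use normalized measure. Let $G=\{1,\tau_1,\tau_2,-1\}$, where $\tau_i$ changes the sign of the $i$-th coordinate.

Put $\iota=-1$ for the Dirichlet condition and $\iota=1$ for the Neumann condition. Let $\chi$ be the character of $G$ with $\chi(\tau_1)=\chi(\tau_2)=\iota$. We use $H$ also for $-\Delta+Q$ on $\mathbb T$. The problem on $R$ is its restriction to
$$\mathcal H=\{u\in L^2(\mathbb T):u\circ\tau=\chi(\tau)u\text{ for }\tau\in G\},$$
and eigenvalues of $H$ always refer to this restriction.

Assume that $a^2/b^2$ is irrational. Fix an oblique primitive $\delta$ and a unit vector $\omega\perp\delta$. Then $\Gamma\cdot\omega=\rho\mathbb Z$ with $\rho=\pi^2/(ab|\delta|)$. For $m\geq1$ put $\kappa=\kappa_m=m\rho$ and
$$\Lambda_m=\{k\in\Gamma:k\cdot\omega=\kappa\}=\kappa\omega+(\theta_m+\mathbb Z)\delta .$$
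We have $\theta_m\equiv m\theta_1$ modulo $1$. The number $\theta_1$ is irrational, because no nonzero vector of $\Gamma$ is orthogonal to $\delta$. The irrationality of $a^2/b^2$ also shows that, for primitive $d$,
$$|d|/|\delta|\in\mathbb Q\quad\Longrightarrow\quad d\in G\delta .\tag{10}$$

For an interval $I$, call $m$ *$I$-obstructed* if $|k|^2-\kappa_m^2\in I$ for some $k\in\Gamma\setminus G\Lambda_m$. We call $R$ *admissible* if $a^2/b^2$ is irrational and the following holds for every oblique primitive $\delta$: there is a constant $C$ such that, for every compact interval $I$ not containing $0$, the $I$-obstructed integers have lower density at most $C|I|$.

**Lemma 4.1.** *a) $R$ is admissible for almost every value of $a/b$.*

*b) $R$ is admissible if $a^2/b^2$ is Diophantine.*

Proof. a) Admissibility is invariant under dilation, so take $a=\pi$ and put $\vartheta=a^2/b^2$. Write $k=(n_1,\sqrt\vartheta\,n_2)$ and $\delta=(l_1,\sqrt\vartheta\,l_2)$. By symmetry we may take $l_1,l_2>0$ and $n_1\le0\le n_2$.

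Let $\vartheta$ range over a subinterval $J$ of a compact interval $J_0\subset(0,\infty)$. The constants below depend only on $l_1,l_2,J_0$, provided that $m$ is large in terms of $I$ and $J$. Put
$$m'=l_1n_2-l_2n_1,\qquad t=(l_1n_1+\vartheta l_2n_2)/\sqrt\vartheta .$$
Then $\rho^2=\vartheta/(l_1^2+\vartheta l_2^2)$ and
$$f(\vartheta):=|k|^2-\kappa_m^2=\rho^2(t^2+m'^2-m^2).$$

Suppose that $m'\ne m$ and $f(\vartheta)\in I$. Then $0\le m'<m$ and $|t|\asymp\sqrt{m(m-m')}$. Also $dt/d\vartheta\asymp m$ throughout $J_0$. Hence $|f'(\vartheta)|\asymp m^{3/2}(m-m')^{1/2}$. The function $f$ is convex, so the set where $f\in I$ has measure
$$O\big(|I|\,m^{-3/2}(m-m')^{-1/2}\big).$$

For fixed $m'$, the values of $t$ at the left end of $J$ form a progression with step $\asymp1$. The relevant ones lie within $O(m|J|)$ of $\pm\sqrt{m^2-m'^2}$, so there are $O(m|J|)$ of them. Summing over $m'$, we find that $m$ is $I$-obstructed on a subset of $J$ of measure at most $C|I||J|$.

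By Fatou's lemma, the integral over $J$ of the lower density is at most $C|I||J|$. Since $J$ is arbitrary, the lower density is at most $C|I|$ almost everywhere in $J_0$. It suffices to know this for countably many $J_0$, $(l_1,l_2)$ and $I$.

b) We use the modified count of Kim [K], which states the following. Let $\mathcal Q$ be a nondegenerate indefinite ternary form. Suppose there are $c,N>0$ such that $\|\mathcal Q-t\mathcal Q'\|>c\|\mathcal Q'\|^{-N}$ for every nondegenerate integral form $\mathcal Q'$, where $t$ is chosen to make the determinants equal. Count the $v\in\mathbb Z^3$ with $\|v\|\le T$ and $\mathcal Q(v)$ in a bounded open interval $I$, omitting those on rational isotropic lines and on rational degenerate planes. This number is asymptotic to $C_{\mathcal Q}|I|T$. The degenerate planes are the planes tangent to the cone $\mathcal Q=0$.

Apply this to $\mathcal Q(k,m)=|k|^2-\rho^2m^2$ on $\Gamma\times\mathbb Z$. The hypothesis holds because two coefficients of $\mathcal Q$ have ratio $a^2/b^2$. Isotropic lines do not contribute when $0\notin I$. A degenerate plane has the form $k\cdot\omega'=\rho m$ with $|\omega'|=1$, and by (10) it is rational only if $\omega'\in G\omega$. Thus the omitted points have $k\in G\Lambda_m$, and the required bound follows. ∎

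Write $L_\delta$ for $L_{p_\delta}$. Near a simple band edge of $L_\delta$, an interval of quasimomenta of length $\varepsilon$ corresponds to an energy interval of length $O(\varepsilon^2)$. This leaves room to avoid the obstructed integers.

**Lemma 4.2.** *Let $R$ be admissible. Let $\lambda_*\ne0$ be a simple eigenvalue of $L_\delta(\theta_*)$, where $\theta_*\in\{0,\frac12\}$, and let $\lambda(\theta)$ be its continuation to nearby $\theta$. There are values $\theta\ne\theta_*$ arbitrarily close to $\theta_*$, each with a sequence $m\to\infty$ along which $\theta_m\to\theta$ modulo $1$ and the following holds.*

*For every smooth $\tilde q$ of mean zero, including $q$, and every sufficiently small $\eta>0$, the number of eigenvalues of $\tilde H$ within $\eta$ of $\kappa_m^2+|\delta|^2\lambda(\theta)$ is eventually equal to the multiplicity of $\lambda(\theta)$ as an eigenvalue of $\tilde L_\delta(\theta)$.*

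Proof. The function $\lambda(\theta)$ is analytic and even about $\theta_*$. For small $\varepsilon$ there is therefore a compact interval $I\not\ni0$, of length $O(\varepsilon^2)$, whose interior contains $|\delta|^2\lambda(\theta)$ whenever $|\theta-\theta_*|\le2\varepsilon$.

The integers with $\theta_m-\theta_*\in[\varepsilon,2\varepsilon]+\mathbb Z$ have density $\varepsilon$. For small $\varepsilon$, those among them that are not $I$-obstructed have positive upper density. By (10), for each primitive $d\notin G\delta$ the inequality
$$\operatorname{dist}(m|d|/|\delta|,\mathbb Z)\ge m^{-1/2}\tag{11}$$
fails only on a set of density zero. A diagonal argument gives a sequence of unobstructed $m$ along which $\theta_m\to\theta\in\theta_*+[\varepsilon,2\varepsilon]$ and each inequality (11) eventually holds.

The rest of the proof applies to any potential, so we drop the tildes. Let $\Lambda_m'=\{k\in\Lambda_m:|k-\kappa\omega|\le\sqrt\kappa\}$. For large $m$ the four sets $\tau\Lambda_m'$ are disjoint. In the basis $e_k$, let $H^\flat$ be obtained from $H$ by deleting every off-diagonal entry $\hat Q(k-k')$ except those with $k,k'$ in the same set $\tau\Lambda'_m$. This operator commutes with $G$.

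Let $T$ be the diagonal operator with entries $T_k=\langle|k|^2-\kappa^2\rangle$. We claim that
$$\|T^{-1}(H-H^\flat)T^{-1}\|\to0.\tag{12}$$
The norm is at most $\sum_{g\ne0}|\hat Q(g)|\sup(T_kT_{k+g})^{-1}$, with the supremum taken over deleted pairs. By (2) it suffices to show that each supremum tends to zero.

Suppose that $T_k$ and $T_{k+g}$ stay bounded along a subsequence. Then $k\cdot g=O(1)$. Let $d$ be a primitive vector parallel to $g$. The component of $k$ orthogonal to $d$ has length $\kappa+O(1/\kappa)$, and this length is a multiple of $\pi^2/(ab|d|)$. Thus $\operatorname{dist}(m|d|/|\delta|,\mathbb Z)=O(1/m)$, and (11) forces $d\in G\delta$. The length is then exactly $\kappa$ for large $m$, so $k$ and $k+g$ lie in the same set $\tau\Lambda'_m$. The pair was therefore not deleted, which proves (12).

The operators $H$ and $H^\flat$ differ from $-\Delta$ by uniformly bounded operators. Hence $T(H-\kappa^2\pm i)^{-1}$ and $T(H^\flat-\kappa^2\pm i)^{-1}$ are uniformly bounded. By (12) and the resolvent identity, the difference of the resolvents tends to zero in norm. Consequently
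$$\|F(H-\kappa^2)-F(H^\flat-\kappa^2)\|\to0$$
for every continuous $F$ of compact support. So the two operators eventually have the same number of eigenvalues in any fixed interval whose endpoints stay away from the spectrum of $H^\flat-\kappa^2$.

The group $G$ permutes the four blocks of $H^\flat$ freely. Since $m$ is unobstructed, the eigenvalues of $H^\flat-\kappa^2$ on $\mathcal H$ that lie in $I$ are exactly those of the single block $\Lambda'_m$ that lie in $I$. That block is a growing finite section of $|\delta|^2L_\delta(\theta_m)$. Its eigenvalues converge, with multiplicity, to those of $|\delta|^2L_\delta(\theta)$. ∎

## § 5. Spectral Invariants

Keep the notation of § 4, and define the real functions
$$Z=\sum_{g\notin\mathbb Z\delta}\hat Q(g)e_g,\qquad Y=\sum_{g\notin\mathbb Z\delta}\frac{\hat Q(g)}{2i\,\omega\cdot g}\,e_g .$$
Then $Z=Q-|\delta|^2p_\delta(\delta\cdot x)$ is Lipschitz and $2\,\omega\cdot\nabla Y=Z$.

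Moreover $Y\in H^2(\mathbb T)$. In a narrow cone around $\pm\delta$ we have $|g|^2|\hat Y(g)|\le C|g|^{-2}$, since $|\omega\cdot g|\ge\rho$. Outside it we have $|g|^2|\hat Y(g)|\le C|g|\varpi(g)$. Both bounds are square summable.

Let $\Phi(\delta\cdot x)$ be the average of $|\nabla Y|^2$ along lines parallel to $\omega$, and put
$$B_i(s)=\frac1{4\omega_i^2}\sum_j\beta_i(j\delta)e^{ijs},\qquad\Psi_\delta=\Phi+\iota(B_1+B_2).$$
The function $\Psi_\delta$ is real, even and integrable. With $h\wedge g=h_1g_2-h_2g_1$, we have for $g=j\delta\ne0$
$$\hat\Psi_\delta(j)=-\frac{|g|^2}4\sum_{h\wedge g\ne0}\frac{h\cdot(g-h)}{(h\wedge g)^2}\,\hat Q(h)\hat Q(g-h)+\frac\iota4\Big(\frac{\beta_1(g)}{\omega_1^2}+\frac{\beta_2(g)}{\omega_2^2}\Big).\tag{13}$$

**Theorem 5.1.** *Let $R$ be admissible, let $q,\tilde q\in C^\infty(R)$ be isospectral, and let $\delta$ be oblique and primitive with $p_\delta\ne0$.*

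*a) The potentials $p_\delta$ and $\tilde p_\delta$ have the same discriminant.*

*b) Let $\phi$ and $\tilde\phi$ be their real normalized eigenfunctions for a nonzero simple periodic or antiperiodic eigenvalue. Then $\langle\Psi_\delta,\phi^2\rangle=\langle\tilde\Psi_\delta,\tilde\phi^2\rangle$.*

Proof. a) Since $p_\delta$ is nonzero and has mean zero, $\lambda_0<0$. Apply Lemma 4.2 with $\lambda_*=\lambda_0$. The spectra of $H$ and $\tilde H$ agree, so $\lambda(\theta)$ is an eigenvalue of $\tilde L_\delta(\theta)$ for a sequence of nonzero $\theta\to0$. The two discriminants therefore agree at infinitely many points accumulating at $\lambda_0$, and so they are equal.

b) Apply Lemma 4.2 to the given eigenvalue. Fix one of the values $\theta$ and its sequence $m$, choosing representatives so that $\theta_m\to\theta$. Put $E_m=\kappa^2+|\delta|^2\lambda(\theta_m)$, and let $E_m'$ be the isolated eigenvalue of $H$ near $E_m$. Let $\phi_\theta$ be a normalized eigenfunction of $L_\delta(\theta)$ for $\lambda(\theta)$, depending continuously on $\theta$. We will prove that
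$$\kappa^2(E_m'-E_m)\to\langle\Psi_\delta,|\phi_\theta|^2\rangle.\tag{14}$$
By a) and isospectrality, the left side is the same for $q$ and $\tilde q$. Letting $\theta\to\theta_*$ will then give b).

*An approximate eigenfunction.* Write $\phi=\phi_{\theta_m}(\delta\cdot x)$ and set
$$u_0=e^{i\kappa\omega\cdot x}\phi,\qquad u=(1-iY/\kappa)u_0 .$$
With $k_m=\kappa\omega+\theta_m\delta\in\Gamma$, the functions $e_{-k_m}u_0$ converge in $C^2(\mathbb T)$. Since $p_\delta\in C^2(\mathbb R)$, we also have $|\hat u_0(k_m+j\delta)|\le C\langle j\rangle^{-4}$. A direct computation gives $(H-E_m)u_0=Zu_0$ and
$$(H-E_m)u=-\frac i\kappa\,e^{i\kappa\omega\cdot x}\big[(YZ-\Delta Y)\phi-2(\delta\cdot\nabla Y)\phi'\big]=:-\frac i\kappa\,e_{k_m}r_m.\tag{15}$$
The functions $r_m$ converge in $L^2(\mathbb T)$. They have no frequencies in $\mathbb Z\delta$, because $YZ=\omega\cdot\nabla(Y^2)$. Thus (15) is orthogonal to $u_0$.

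The function $Y^2Z=\frac23\,\omega\cdot\nabla(Y^3)$ also averages to zero along $\omega$. Taking real parts and integrating by parts, we find
$$\kappa^2\langle(H-E_m)u,u\rangle=\int_{\mathbb T}\Big(-Y\Delta Y\,|\phi|^2-Y\,\nabla Y\cdot\nabla|\phi|^2\Big)=\int_{\mathbb T}|\nabla Y|^2|\phi|^2\to\langle\Phi,|\phi_\theta|^2\rangle.\tag{16}$$

*The reflected terms.* Let $\tau\ne1$, so that $|\tau k_m-k_m|\asymp\kappa$. By (15) and the Riemann–Lebesgue lemma,
$$\langle(H-E_m)u,u\circ\tau\rangle=\langle(H-E_m)u,u_0\circ\tau\rangle+o(\kappa^{-2})=\langle u,(Zu_0)\circ\tau\rangle+o(\kappa^{-2}).$$
The number $\langle Yu_0,(Zu_0)\circ\tau\rangle$ is the Fourier coefficient at $\tau k_m-k_m$ of a sequence of functions converging in $H^1(\mathbb T)$. It is therefore $o(1/\kappa)$. Hence
$$\langle(H-E_m)u,u\circ\tau\rangle=\sum_{k,k'\in\Lambda_m}\hat u_0(k')\overline{\hat u_0(k)}\,\hat Z(\tau k'-k)+o(\kappa^{-2}).\tag{17}$$

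Fix a small $c>0$. The terms with $k$ or $k'$ at distance more than $c\kappa$ from $k_m$ contribute $O(\kappa^{-3})$. In the remaining terms, (2) shows that $\hat Z(\tau k'-k)$ is $O(\kappa^{-4})$ for $\tau=-1$ and $O(\kappa^{-2})$ for $\tau=\tau_i$.

If $k-k_m$ and $k'-k=j\delta$ are fixed, then for large $m$
$$\kappa^2\hat Z(\tau_1k'-k)=\kappa^2\hat Q(2k_1+j\delta_1,j\delta_2),$$
and by (4) this tends to $\beta_1(j\delta)/(4\omega_1^2)$. The case of $\tau_2$ is the same. By dominated convergence, $\kappa^2$ times (17) tends to $\langle B_i,|\phi_\theta|^2\rangle$ for $\tau=\tau_i$, and to $0$ for $\tau=-1$.

*Passage to the eigenvalue.* Given $\varepsilon>0$, choose a trigonometric polynomial $P$ with no frequencies in $\mathbb Z\delta$ such that $\|r_m-P\|<\varepsilon$ for large $m$. Define $P_1$ by $\hat P_1(g)=\hat P(g)/(2\,\omega\cdot g)$, and put $v=u+i\kappa^{-2}e_{k_m}P_1$. Then
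$$(H-E_m)v=-\frac i\kappa\,e_{k_m}(r_m-P)+O(\kappa^{-2})\qquad\text{in }L^2.$$
Replacing $u$ by $v$ changes each number $\langle(H-E_m)u,u\circ\tau\rangle$ by $O(\kappa^{-3})$.

Let $V=\frac12\sum_\tau\chi(\tau)\,v\circ\tau\in\mathcal H$. We have shown that, for large $m$,
$$\|V\|\to1,\qquad\|(H-E_m)V\|\le\frac{4\varepsilon}\kappa,\qquad\kappa^2\langle(H-E_m)V,V\rangle\to\langle\Psi_\delta,|\phi_\theta|^2\rangle .$$
All eigenvalues of $H$ other than $E_m'$ lie at distance at least $\eta/2$ from $E_m$. So the component $V^\perp$ of $V$ orthogonal to the eigenfunction of $E'_m$ tends to zero, and
$$|\langle(H-E_m)V^\perp,V^\perp\rangle|\le\frac2\eta\,\|(H-E_m)V\|^2\le\frac{32\,\varepsilon^2}{\eta\kappa^2}.$$
The other component contributes $(E'_m-E_m)(1+o(1))$ to $\langle(H-E_m)V,V\rangle$. Since $\varepsilon$ is arbitrary, (14) follows. ∎

## § 6. The Oblique Directions

From now on $R$ is admissible, $q$ satisfies (A), and $\tilde q$ is isospectral to $q$. By (6), Theorem 5.1 applies to every oblique primitive $\delta$. Apart from the equality of the means, this theorem is the only consequence of isospectrality that we use.

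Since $|\gamma_j(\tilde p_\delta)|=|\gamma_j(p_\delta)|$, Lemma 2.2 gives $\tilde c_\alpha=\sigma_\alpha c_\alpha$ with signs $\sigma_\alpha=\pm1$. As $c_\alpha\neq0$, it also gives a number $N_0$ such that
$$\gamma_j(\tilde p_\delta)=\sigma_{[j\delta]}\,\gamma_j(p_\delta)\ne0\qquad\text{for }j\underline\delta\ge N_0 .$$
Call a primitive $\delta$ *large* if $\underline\delta\ge N_0$. We increase $N_0$ so that $\|p_\delta\|_\infty<1/4$ for large $\delta$.

Let $p_\delta^*$ have Fourier coefficients $\sigma_0\sigma_{[j\delta]}\hat{\tilde p}_\delta(j)$. It is either $\tilde p_\delta$ or its translate by $\pi$. So it has the discriminant of $p_\delta$, and
$$\gamma_j(p^*_\delta)=\sigma_0\,\gamma_j(p_\delta)\qquad\text{for }j\underline\delta\ge N_0.\tag{18}$$
The function $S(g)=\sigma_{[g]}\hat{\tilde Q}(g)-\hat Q(g)$ is expandable, and
$$\sigma_0p^*_\delta(s)-p_\delta(s)=|\delta|^{-2}\sum_{j\ne0}S(j\delta)e^{ijs}.\tag{19}$$

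**Lemma 6.1.** *We have $\sigma_0=1$.*

Proof. Suppose that $\sigma_0=-1$, and let $p=p_\delta$ with $\delta$ large. Let $v$ be the logarithmic derivative of the positive periodic eigenfunction of $L_p$. It is odd and periodic, so $v(0)=v(\pi)=0$, and it satisfies $p=v'+v^2+\lambda_0$.

The Darboux operator $d/ds-v$ intertwines $L_p$ with $L_{p-2v'}$ and reverses parity. Thus $p-2v'$ has the eigenvalues of $p$, with $\mu_j$ and $\nu_j$ interchanged for every $j\geq1$. By (18) the same is true of $p_\delta^*$. Green's identity shows that every $j$ is matched for these two potentials when $W$ is their difference. Lemma 3.1 a) gives $p^*_\delta=p-2v'$, that is,
$$p^*_\delta+p=2v^2+2\lambda_0.\tag{20}$$

At a maximum of $|v|$ we have $v'=0$, so $\|v\|_\infty^2\le2\|p\|_\infty$. Hence $|v'|\le4\|p\|_\infty$ and $v=O(K_\delta)$. Since $-\lambda_0$ is the mean of $v^2$, we also have $\lambda_0=O(K_\delta^2)$.

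By (19) and (20), $S(\delta)$ and $S(2\delta)$ are $O(|\delta|^{-10})$ in oblique cones. Lemma 2.1 now gives $S(j\delta)=O(j^{-10})$ for each fixed large $\delta$. By (5), the fifth derivative of $v^2$ vanishes at $0$ and $\pi$.

At these two points, (6) and the equation for $v$ give $v=v''=0$, $v'=p-\lambda_0$ and $v''''=p'''$. Therefore
$$0=(v^2)^{(5)}=10\,(p-\lambda_0)\,p'''\qquad\text{at }0\text{ and }\pi .$$
Let $\underline\delta\to\infty$ within a fixed nonzero class $\alpha$. By (3),
$$p(0)=\frac{\pi^4}{720}K_\delta\big(c_0+15c_\alpha+o(1)\big),\qquad p(\pi)=\frac{\pi^4}{720}K_\delta\big(c_0-15c_\alpha+o(1)\big).$$
Together with (6), this yields
$$(c_0+15c_\alpha)(c_0+c_\alpha)=(c_0-15c_\alpha)(c_0-c_\alpha)=0 .$$
The sum of these two products is $2c_0^2+30c_\alpha^2$, which is positive by (A). This is a contradiction. ∎

**Theorem 6.2.** *For every oblique $g$ we have $\hat{\tilde Q}(g)=\sigma_{[g]}\hat Q(g)$.*

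Proof. Apply Lemma 3.1 to $p_\delta$ and $p_\delta^*$ with $W=p^*_\delta-p_\delta$. By (18), Lemma 6.1 and Green's identity, every $j$ with $j\underline\delta\ge N_0$ is matched. For large $\delta$, part a) gives $W=0$, so $S$ vanishes on the multiples of $\delta$.

By Lemma 2.1, $S$ decreases rapidly in every oblique cone. Thus (19) shows that $W\in C^\infty(\mathbb R)$ for every oblique primitive $\delta$. In particular $p_\delta$ and $p^*_\delta$ have the same odd derivatives at $0$ and $\pi$. By (6), Lemma 3.1 b) applies and gives $W=0$. ∎

## § 7. The Last Sign and the Coordinate Directions

Reflection of $\tilde q$ in a midline multiplies $\hat{\tilde Q}(g)$ by a character of $[g]$. We may therefore arrange that $\sigma_{(1,0)}=\sigma_{(0,1)}=1$. Write $\sigma(g)=\sigma_{[g]}$.

For oblique primitive $\delta$, Theorem 6.2 gives $\tilde p_\delta(s)=p_\delta(s+s_\delta)$, where $e^{is_\delta}=\sigma(\delta)$. Put
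$$W_\delta(s)=\tilde\Psi_\delta(s+s_\delta)-\Psi_\delta(s).$$
We use Lemma 3.1 with $p=\tilde p=p_\delta$ and $W=W_\delta$. By Theorem 5.1 b), the index $j$ is matched whenever $\gamma_j$, $\mu_j$ and $\nu_j$ are all nonzero. This covers all but finitely many $j$, and it covers every $j$ when $\delta$ is large.

Theorem 6.2 also gives $\tilde\beta_i(g)=\sigma(g)\beta_i(g)$ for oblique $g$. The linear terms in (13) therefore cancel in $W_\delta$. For $j\ne0$ we obtain $\hat W_\delta(j)=-\frac14|j\delta|^2X(j\delta)$, where
$$X(g)=\sum_{h\wedge g\ne0}\frac{h\cdot(g-h)}{(h\wedge g)^2}\Big[\sigma(g)\hat{\tilde Q}(h)\hat{\tilde Q}(g-h)-\hat Q(h)\hat Q(g-h)\Big].\tag{21}$$
By Lemma 3.1 a),
$$X(j\delta)=0\qquad\text{for large }\delta\text{ and }j\ne0.\tag{22}$$

**Lemma 7.1.** *We have $\sigma_{(1,1)}=1$.*

Proof. Suppose not. Then $\sigma(g)=(-1)^{n_1n_2}$ for $g=(\pi n_1/a,\pi n_2/b)$. Hence $\sigma(h)\sigma(h')\sigma(h+h')=(-1)^n$, where $n$ is the determinant of the integer coordinates of $h$ and $h'$.

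By (3) and (A), we can fix an oblique primitive $d$ such that
$$\Sigma:=\sum_{j>0,\ j\text{ odd}}\hat Q(jd)\ne0 .$$
Complete $d$ to a basis $d,d'$ of $\Gamma$, and take $g=Nd+d'$ with $N\to\infty$ odd. This vector is primitive and eventually large. Write $h=jd+ld'$, so that $h\wedge g=(j-lN)(d\wedge d')$. We divide the sum (21) into three parts.

(i) Suppose that $l\ne0,1$ and $|j-lN|\ge N/4$. Both components of $g$ are $\asymp N$ in size. By (2), these terms contribute at most
$$CN^{-2}\sum_h\varpi(h)\varpi(g-h)\sum_{i=1}^2|h_i||g_i-h_i|=O(N^{-5}\log N).$$

(ii) Suppose that $l\ne0,1$ and $0<|j-lN|<N/4$. Both components of $h$ then have size $\asymp|l|N$, and both components of $g-h$ have size $\asymp|l-1|N$. Each term is
$$O\big(N^{-6}|l|^{-3}|l-1|^{-3}(j-lN)^{-2}\big),$$
so their sum is $O(N^{-6})$.

(iii) The lines $l=0$ and $l=1$ contribute equally, by the symmetry $h\mapsto g-h$. On $l=0$, the terms with $|j|>N/2$ contribute $O(N^{-5})$. For $0<|j|\le N/2$, both $jd$ and $g-jd$ are oblique, and the bracket in (21) equals
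$$((-1)^j-1)\,\hat Q(jd)\,\hat Q(g-jd).$$
Put $\psi(n)=\hat Q(nd+d')\;d\cdot(nd+d')$. Pairing $j$ with $-j$, these terms give
$$-\frac2{(d\wedge d')^2}\sum_{0<j\le N/2,\ j\text{ odd}}\hat Q(jd)\,\frac{\psi(N-j)-\psi(N+j)}j .$$
For even $n$, (3) gives $\psi(n)=cn^{-3}+c'n^{-4}+O(n^{-5})$, where $c=c_{[d']}|d|^2d_1^{-2}d_2^{-2}\ne0$. The difference quotient above is therefore $6cN^{-4}+O(jN^{-5})$.

Adding the three parts, we get
$$X(Nd+d')=-\frac{24\,c\,\Sigma}{(d\wedge d')^2}\,N^{-4}+O(N^{-5}\log N).$$
This contradicts (22). ∎

**Proof of Theorem 1.1.** After the reflection made above, all oblique Fourier coefficients of $Q$ and $\tilde Q$ agree. Thus
$$\tilde Q-Q=f_1(x_1)+f_2(x_2),$$
where each $f_i$ is even and has mean zero. Let $F_i(x_i)=\int_0^{x_i}f_i$ and $U_i=F_i\,\partial_iQ$. Each $F_i$ vanishes at both ends of the corresponding side of $R$. Each $U_i$ is the even periodic extension of a function in $C^\infty(R)$.

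For oblique $g$, a term of (21) can now be nonzero only if $h$ or $g-h$ lies on an axis. If both do, they are orthogonal and the term vanishes. For $h=(t,0)$ the term is
$$g_2^{-2}\,\frac{g_1-t}t\,\hat f_1(t)\,\hat Q(g_1-t,g_2).$$
Summing these and the symmetric terms gives
$$\tfrac12X(g)=g_2^{-2}\,\hat U_1(g)+g_1^{-2}\,\hat U_2(g).\tag{23}$$
In particular $X$ is expandable. By (22) and Lemma 2.1 it decreases rapidly in oblique cones, so every $W_\delta$ belongs to $C^\infty(\mathbb R)$. By (6) and Lemma 3.1 b), $W_\delta=0$ for every oblique primitive $\delta$. Hence (23) vanishes for all oblique $g$.

Fix $g_2\ne0$ and sum (23) over the odd multiples $g_1$ of $\pi/a$. The sum of $\hat U_1(g)$ is the coefficient at $g_2$ of $\frac12[U_1(0,\cdot)-U_1(a,\cdot)]$, which is zero. For the second term we use
$$\sum_{g_1}g_1^{-2}\cos g_1x_1=\frac a4(a-2x_1),\qquad0\le x_1\le a .$$
It follows that all nonconstant cosine coefficients of
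$$\int_0^a(a-2x_1)\,U_2\,dx_1=F_2(x_2)M_2'(x_2)$$
vanish. This function is therefore constant, and it is zero because $F_2(0)=0$. By (B), $M_2'\ne0$ on a dense set, so $F_2=0$. In the same way $F_1=0$. Hence $\tilde q=q$. ∎

**Proof of Theorem 1.2.** a) Consider the potentials that satisfy (A) and for which $M_i'$ and $M_i''$ have no common zero, for $i=1,2$. They satisfy (B) and form an open set in the $C^2$ topology.

To see that this set is dense, first add a small multiple of $x_1^2x_2^2$ to achieve (A). Then add $t(a-2x_1)(b-2x_2)$, which changes each $M_i'$ by a nonzero constant times $t$. By Sard's theorem, almost every small $t$ gives a potential in the set.

b) The functions $M_1$ and $M_2$ are analytic. If either is constant on an interval, it is constant, and then $\int_R(a-2x_1)(b-2x_2)\,q\,dx=0$. ∎

**Proof of Theorem 1.3.** Let $R'=[0,a/2]\times[0,b/2]$. The restrictions of $q$ and $\tilde q$ to $R'$ have the same extensions $Q$ and $\tilde Q$ as before, and the lattice of $R'$ is $2\Gamma$. By symmetry, $w$ and $\tilde w$ vanish at the three corners of $R'$ other than the origin. So $q$ satisfies (A) on $R'$.

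The directional potential for $R'$ in the direction $2\delta$ is $p(s)=\frac14p_\delta(s/2)$, and
$$D_{p_\delta}(4\lambda)=D_p(\lambda)^2-2 .$$
Theorem 5.1 a) thus gives $D_p^2=D_{\tilde p}^2$. Both discriminants are positive for very negative $\lambda$, so $D_p=D_{\tilde p}$.

Simple periodic and antiperiodic eigenvalues of $L_p$ correspond to simple periodic eigenvalues of $L_\delta$. The function $\Psi$ for $R'$ and $2\delta$ is $\Psi_\delta(s/2)$. Hence both conclusions of Theorem 5.1 hold for the restrictions to $R'$.

The arguments of § 6 and of this section now show that $\tilde q|_{R'}$ is a reflection of $q|_{R'}$. Since $w(0,0)\ne0$ and $\tilde w$ vanishes at the other three corners of $R'$, this reflection is the identity. ∎
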